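\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[The capillary Bernstein problem]{The capillary Bernstein problem: boundary growth, and counterexamples at every angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every contact angle we construct a non-affine capillary minimal graph over $\R^8_+$. It blows down to the cylinder over a seven-dimensional cone, which we prove is minimizing at every angle, as conjectured by Firester, Tsiamis and Wang. We also prove, in all dimensions, that an entire capillary minimal graph is affine once its boundary values obey a one-sided, slightly superlinear bound.
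\end{abstract}

\maketitle

This paper concerns minimal graphs over $\R^n_+=\{x_1>0\}$ with constant contact angle $\theta$, that is, solutions $u\in C^2(\R^n_+)\cap C^1(\overline{\R^n_+})$ of
\begin{equation}\label{eq:pde}
\dv\frac{Du}{\sqrt{1+|Du|^2}}=0\ \text{ in }\R^n_+,\qquad \frac{-D_1u}{\sqrt{1+|Du|^2}}=\cos\theta\ \text{ on }\del\R^n_+ .
\end{equation}
Edelen, Li and Zhu \cite{ELZ} proved that $u$ is affine if $Du$ is bounded, or if $n\le k_*(\theta)$, where $k_*(\theta)$ is the first dimension in which a minimizing capillary cone of angle $\theta$ can be singular. We replace the gradient bound by a one-sided growth condition on the boundary values alone, and we show that from dimension eight on some such condition is needed, whatever the angle.

\begin{theorem}\label{thm:main}
Let $\theta\in(0,\pi)$ and $n\ge2$.
\begin{enumerate}
\item There is $\alpha=\alpha(n,\theta)>0$ such that a solution $u$ of \eqref{eq:pde} is affine whenever $u$ or $-u$ is bounded above on $\del\R^n_+$ by a multiple of $(1+|x|)^{1+\alpha}$.
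\item If $n\ge8$, then \eqref{eq:pde} has a non-affine solution $u\in C^\infty(\overline{\R^n_+})$.
\end{enumerate}
\end{theorem}

The closest result to (1) is due to Wang, Wei, Xia and Zhang \cite{WWXZ}, following \cite{WWZ}. They allow anisotropic integrands, and assume a one-sided linear bound on the whole half-space. For graphs without boundary, superlinear growth conditions appear in \cite{Simon, EH}; see also \cite{Yang}. As far as we know, non-affine solutions of \eqref{eq:pde} were previously available only for $\theta=\pi/2$, by halving the graph of Bombieri, De Giorgi and Giusti \cite{BDG}. Their existence at other angles was suggested in \cite[Remark 0.2]{ELZ}.

\begin{remark}
Wang and Zhang \cite{WZ} proved that $k_*(\theta)\ge5$ for all $\theta$, and that $k_*(\theta)\ge7$ when $|\theta-90^\circ|<4.58^\circ$. In the latter range the problem is therefore settled: all solutions are affine if and only if $n\le7$. The same will follow for every angle if the conjectured bound $k_*\ge7$ holds. We do not prove that bound.
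\end{remark}

Part (2) requires a singular minimizing cone of each angle. Recall that the capillary energy of a set $F\subset\R^{n+1}_+$ of locally finite perimeter is
\[
\cA^\theta(F)=\haus^n(\del^*F\cap\R^{n+1}_+)-\cos\theta\,\haus^n(\del^*F\cap\del\R^{n+1}_+).
\]
The two sets measured here are the \emph{interface} and the \emph{wetted region}. Energies are always compared in a bounded open set outside which the competitors agree, and a \emph{minimizer} is a set whose energy no compactly supported change decreases. Taking complements exchanges $\theta$ and $\pi-\theta$.

\begin{theorem}\label{thm:cone}
For every $\theta\in(0,\pi/2]$ there are an $O(2)\times O(5)$-invariant cone $E\subset\R^8_+$, whose interface $\bC$ is singular exactly at the origin, and a constant $c>0$, such that
\begin{equation}\label{eq:strict}
\cA^\theta(P)-\cA^\theta(E)\ge c\int_{P\Delta E}\frac{\dist(x,\bC)}{|x|^2}\,dx
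\end{equation}
whenever $P\subset\R^8_+$ and $P\Delta E$ is bounded. In particular $k_*(\theta)\le7$ for all $\theta\in(0,\pi)$.
\end{theorem}

The cone is the one called $\bC_{7,2,\theta}$ by Firester, Tsiamis and Wang \cite{FTW}. They constructed it, proved that it is minimizing for $\theta$ near $0$ and near $\pi/2$, and conjectured that it is minimizing for every $\theta$. They also announce further work on the stability and minimality of this family. For the intermediate angles we know of no earlier singular minimizing cone in any dimension.

We prove Theorem \ref{thm:cone} with a sub-calibration, as \cite{DPP, DPM2} did for Simons and Lawson cones. The difficulty is that $\bC$ is not explicit. We slice the space, somewhat in the spirit of \cite{Lawlor}, so that on each slice the vector field can be written down in terms of a few parameters. A flux across the slices moves the surplus of the good slices to the bad ones. What remains is one scalar inequality along the profile curve, and this follows from an invariant region for the profile equation.

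The barriers of \cite{BDG} use an odd symmetry which $\bC$ lacks. Simon \cite{Simon} showed in the interior case that one can instead perturb $\bC\times\R$ along a Jacobi field which is linear in the vertical variable. We adopt this idea, and carry it out by an iteration over scales for minimizers, with weighted supremum bounds modelled on \cite{Sz, ES}. Part (1) of Theorem \ref{thm:main} is independent of the rest, and comes from the Harnack method of Bombieri and Giusti \cite{BG}. Section \ref{sec:further} records some consequences and what is left open.

\section{Proofs of Main Theorems}

Given a minimizer in $\R^{n+1}_+$, we write $M$ for its interface, $\nu$ for the outer normal, and $A=D\nu$ for the second fundamental form. The regular set $\reg M$ includes the regular boundary points. There $\nu_1=\cos\theta$, and $\eta$ denotes the outer conormal. A \emph{Jacobi field} is a solution of
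\[
(\Delta+|A|^2)v=0,\qquad \del_\eta v=\cot\theta\,A(\eta,\eta)\,v .
\]
The components $\nu_j$ with $j\ge2$ are examples. We use the following known facts.

\begin{itemize}
\item[(F1)] Minimizers are compact in $L^1_{loc}$. Along a convergent sequence the wetted regions converge in $L^1_{loc}$, and the interfaces converge locally in Hausdorff distance, and smoothly near regular points of the limit. This remains true if the energies contain smooth volume terms tending to zero. See \cite{DPM}.
\item[(F2)] For an entire minimizer with $M\neq\emptyset$, one has $\dim\sing M\le n-4$ and $\haus^n(M\cap B_R)\le CR^n$, and $\reg M$ is connected with non-empty boundary. Its tangent cones at infinity are minimizers with non-empty interface. See \cite{CEL} and \cite[Lemma 1.1, Theorem 2.4]{ELZ}.
\item[(F3)] The subgraph of a solution of \eqref{eq:pde} is a minimizer. If the solution is not affine, no tangent cone at infinity is planar. A minimizing cone is planar if $A\equiv0$ on $\reg M$, or if $\nu_{n+1}>0$ almost everywhere on $M$. See \cite[Theorem 0.3, Lemmas 1.2, 1.3]{ELZ}.
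\item[(F4)] There is $c=c(n,\theta)>0$ such that, for a minimizer in $B_1$ and $g\in C^1(B_1)$, one has $c\min_{k\in\R}\|g-k\|_{L^{n/(n-1)}(M\cap B_c)}\le\|\nabla g\|_{L^1(M\cap B_1)}$. See \cite[Remark 2.5]{ELZ}.
\end{itemize}
We also use the submodularity $\cA^\theta(F\cap F')+\cA^\theta(F\cup F')\le\cA^\theta(F)+\cA^\theta(F')$.

\subsection*{The cone}
Write $x=(x',x'')\in\R^3\times\R^5$, $r=|x'|$, $t=|x''|$, and let $\omega\in[0,\pi/2]$ be the angle between $x'$ and $e_1$. The word \emph{invariant} refers to $O(2)\times O(5)$ acting on $(x_2,x_3)$ and $x''$. Given a smooth rotationally symmetric function $\ell(\omega)$ on the closed hemisphere, put
\begin{gather*}
a=e^\ell,\qquad b=a^2,\qquad W=\sqrt{1+b+\ell'^2},\\
h=\ell'\cot\omega,\qquad w=h+2b-1,\qquad \kappa=2-\frac{5b+h}{1+b}.
\end{gather*}
The cone $E=\{r<a(\omega)t\}$ has outer normal $\nu=(e_r-\ell'e_\omega-ae_t)/W$. So its interface $\bC$ is minimal with contact angle $\theta$ if and only if
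\begin{equation}\label{eq:ode}
\frac1{\sin\omega}\Big(\frac{\ell'\sin\omega}{W}\Big)'=\frac{2-4b}{W},\qquad \frac{\ell'}{W}\Big|_{\omega=\pi/2}=\cos\theta .
\end{equation}
Since $b'=2b\ell'$ and $WW'=(b+\ell'')\ell'$, the differential equation gives $b+\ell''=\kappa W^2$, and then
\begin{equation}\label{eq:system}
\begin{aligned}
W'&=\kappa\ell'W, &\qquad \ell''&=h-2w+\kappa\ell'^2,\\
h'&=(\kappa h-1)\ell'-2w\cot\omega, & w'&=G\ell'-2w\cot\omega,
\end{aligned}
\end{equation}
where $G=\kappa h-1+4b=(3b-w)(2b+w)/(1+b)$.

The existence statement in the next lemma is from \cite{FTW}. We reprove it along with the estimates we need. The function $\bar h$ comes from the one-phase solution which is the limit of the cones as $\theta\to0$.

\begin{lemma}\label{lem:profile}
For each $\theta\in(0,\pi/2]$ there is a solution of \eqref{eq:ode} such that
\begin{equation}\label{eq:region}
w\ge0,\qquad 4w\cot^2\omega\le h\le\bar h(b):=\frac{8-8b-b^2}{8+8b+3b^2}.
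\end{equation}
These inequalities imply
\begin{equation}\label{eq:crude}
b<\frac9{10},\qquad 0\le h\le\frac{1-b}{1+b},\qquad w\le\frac{6b^2(2+b)}{8+8b+3b^2}\le\frac{3b^2}{2+b}\le b .
\end{equation}
\end{lemma}

\begin{proof}
The implication is immediate. For $\theta=\pi/2$ take $b\equiv1/2$. Otherwise consider the local solution which is regular at $\omega=0$ and has $b(0)=b_0\in(0,1/2)$. Then $w(0)=0$, $h(0)=1-2b_0<\bar h(b_0)$ and $0<G(0)<1$. By \eqref{eq:system}, $w=\frac14G(0)h(0)\omega^2+o(\omega^2)$. Hence for small $\omega>0$
\[
w>0,\qquad \Theta:=\ell'-4w\cot\omega>0,\qquad h<\bar h(b).
\]
Suppose one of these fails for the first time at some $\omega_1<\pi/2$. Up to $\omega_1$ we have \eqref{eq:crude}. In particular $G>0$, and $(w\sin^2\omega)'=G\ell'\sin^2\omega$ shows that $w(\omega_1)>0$.

If $\Theta(\omega_1)=0$, then $4w\cot^2\omega=h$ and $\ell'^2=4wh$ at that point, so
\[
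\Theta'=h+2w+\kappa\ell'^2-4hG+12w\cot^2\omega=2w-4h(2b-1)(2-\kappa).
\]
This is positive if $b\le1/2$. If $b>1/2$, then $q=h(2b-1)$ lies in $(0,1/12]$, while $2-\kappa\le5/2$ and $w\ge2\sqrt q$. So again $\Theta'\ge4\sqrt q-10q>0$, which is impossible at a first zero.

Finally, $\bar h$ satisfies $2b\,d\bar h/db=\kappa\bar h-1$ when $\kappa$ is evaluated at $h=\bar h$. Indeed both sides equal $-32b(8+4b-b^2)/(8+8b+3b^2)^2$. So if $h=\bar h(b)$ at $\omega_1$, then $(h-\bar h(b))'=-2w\cot\omega<0$ there, which is also impossible.

Thus \eqref{eq:region} persists. Now $\ell$ is increasing and bounded, and $d\log W=\kappa\,d\ell$ with $\kappa$ bounded. Hence the solution extends smoothly to $\pi/2$. The value of $\ell'/W$ there depends continuously on $b_0\in(0,1/2]$ and vanishes for $b_0=1/2$. Moreover $b(\pi/2)\ge1/2$, because $h(\pi/2)=0$, and $\kappa=(1-b-w)/(1+b)\ge1-3b$. Therefore $\log W(\pi/2)\ge-\frac12\log(2b_0)-\frac32$, and $\ell'/W\to1$ at $\pi/2$ as $b_0\to0$. Every angle is attained.
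\end{proof}

Fix such a solution, and define functions of $\omega$ by
\begin{gather*}
f=\frac{9w}{10b},\qquad \zeta=fh,\qquad \delta=bf^2\cot^2\omega,\qquad L=\frac{9b-5}4+\zeta^2+\delta,\\
\Lambda_0=\frac{9(2b-1)}{10b}\Big(1-\frac{h(5b+h)}{1+b}\Big),\qquad \Lambda=\Lambda_0+2f\cot^2\omega .
\end{gather*}
They are smooth, since $w=O(\omega^2)$.

\begin{lemma}\label{lem:scalar}
We have
\begin{equation}\label{eq:flux}
\frac1{\sin\omega}\Big(\frac{bf\cos\omega}{W}\Big)'=-\frac bW\Lambda .
\end{equation}
Moreover $0\le\zeta\le\frac14$, $0\le\delta\le\frac1{16}$, $-\frac54\le L\le\frac9{10}$, and $L<\Lambda$ on $[0,\pi/2]$.
\end{lemma}

\begin{proof}
By \eqref{eq:system}, the left side of \eqref{eq:flux} is $-\frac9{10W}\big(w(1+\kappa h)-hG+2w\cot^2\omega\big)$. Since $w(1+\kappa h)-hG=(2b-1)(1-(2-\kappa)h)$, this gives \eqref{eq:flux}.

By \eqref{eq:crude}, $\zeta\le\frac{27}{20}\frac{b(1-b)}{1+b}\le\frac{27}{20}(3-2\sqrt2)<\frac14$. By \eqref{eq:region}, $\delta=\frac9{10}fw\cot^2\omega\le\zeta/4$. The bounds on $L$ follow. Since $bf\le2$ we have $\delta\le2f\cot^2\omega$, so it remains to prove that
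\[
J:=\Lambda_0-\frac{9b-5}4-\zeta^2>0 .
\]

Suppose $b\le1/2$, and put $\sigma=1-2b$, so that $h=w+\sigma$. Then
\[
\Lambda_0=-\frac{9\sigma\,(6b^2-w(2+b+w))}{10b(1+b)}\ge-\frac{27b\sigma}{5(1+b)}+\sigma f .
\]
Here \eqref{eq:crude} gives $w\le\frac3{10}$, $f\le\frac{27}{50}$ and $h+w\le1$. Hence
\[
\zeta^2-\sigma f=f^2w^2+\sigma f\,(f(h+w)-1)\le f^2w^2<\tfrac1{36}.
\]
As $171b^2-128b+25>1$ for all $b$, we obtain
\[
J>\frac{171b^2-128b+25}{20(1+b)}-\frac1{36}>\frac1{30}-\frac1{36}.
\]

Suppose $b\ge1/2$, and now put $\sigma=\frac9{10}-b$. We have $8-8b-b^2\le(b+\frac{89}{10})\sigma$ and $(b+\frac{89}{10})(1+b)\le\frac98(8+8b+3b^2)$. Hence $h\le\frac{9\sigma}{8(1+b)}$. Also $5b+h\le1+4b\le\frac43(1+b)^2$ and $f\le\frac9{10}$. It follows that
\[
\frac{h(5b+h)}{1+b}\le\frac32\sigma,\qquad b\zeta^2\le\frac{81}{100}\cdot\frac{81}{64}\cdot\frac{\sigma^2}4\le\frac3{10}\sigma^2 .
\]
Therefore
\begin{align*}
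bJ&\ge\tfrac9{10}\big(\tfrac45-2\sigma\big)\big(1-\tfrac32\sigma\big)-\big(\tfrac9{10}-\sigma\big)\big(\tfrac{31}{40}-\tfrac94\sigma\big)-\tfrac3{10}\sigma^2\\
&=\tfrac1{400}(9-32\sigma+60\sigma^2)>0. \qedhere
\end{align*}
\end{proof}

Next we solve the problem on a single slice $\{\omega=\text{const}\}$. Set
\[
T(y)=\tfrac12(1-y^2)\ \text{ for }0<y\le1,\qquad T(y)=y^{-1}-1\ \text{ for }y\ge1 .
\]

\begin{lemma}\label{lem:slice}
There are functions $S,Q$ of $(\omega,y)$, smooth on each side of $\{y=1\}$ and with $S=0$, $Q=1$ there, such that
\begin{gather}
yS_y+2S+4-4yQ+y^2Q_y=\zeta yT_y+LT,\label{eq:slice}\\
\cN:=2S+bS^2+Q^2-1-2\zeta T+\delta T^2\le0.\label{eq:norm}
\end{gather}
\end{lemma}

\begin{proof}
\emph{The range $y\ge1$.} Let $z=1-1/y\in[0,1)$, so that $T=-z$ and $y^2\del_y=\del_z$. Take
\[
S=\tfrac32z-\big(\tfrac94+\tfrac52\zeta+\tfrac12L\big)z^2,\qquad Q=(1-z)\big(1-(\tfrac12+\zeta)z\big).
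\]
Both sides of \eqref{eq:slice} equal $-\zeta+(\zeta-L)z$. The quartic $\cN$ has no constant or linear term, and its $z^2$ coefficient is $\frac{9b-5}4+\zeta^2+\delta-L=0$. Its $z^4$ coefficient is positive. So it suffices to check \eqref{eq:norm} at $z=1$. There $Q=0$ and $-S=\frac34+\frac52\zeta+\frac12L\in(0,2)$. Hence $\cN=S(2+bS)-(1-2\zeta-\delta)<0$.

\emph{The range $y\le1$.} Let $z=1-y\in[0,1)$, and put
\[
k=\frac{3L+5}{14}>0,\qquad B=b+\frac49(\zeta^2+\delta)=\frac{4L+5}9=\frac{56k-5}{27}.
\]
Put also $U_0=\frac{11}{12}-\frac k6$ and $U=U_0-kz$, so that $U\ge(2-L)/4>0$. Take
\[
S=-\tfrac32z-Uz^2,\qquad Q=Q_0+\zeta Q_1,\qquad Q_0=1+\tfrac32z-\tfrac52kz^2,\qquad Q_1=\tfrac13(y-y^4).
\]
With $Q_0$ in place of $Q$, the left side of \eqref{eq:slice} expands to $\frac{14k-5}3(z-\frac12z^2)=LT$. Also $y^2\del_yQ_1-4yQ_1=-y^2=yT_y$. This proves \eqref{eq:slice}.

Both $Q_1$ and $T$ lie in $[0,z]$, and $z\le\frac23|S|$. Moreover
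\[
T-Q_0Q_1\ge T-(1+\tfrac32z)Q_1=\tfrac16z^3(3+4y+3y^2)\ge0 .
\]
Consequently
\[
\cN\le2S+BS^2+Q_0^2-1=z^3H(z),\qquad H=-\tfrac{11}2k+\tfrac{25}4k^2z+B(3U+zU^2).
\]
Since $\del_z(zU^2)=(U_0-kz)(U_0-3kz)\ge-\frac13U_0^2\ge-\frac27$, we have
\[
27H_z\ge\tfrac{675}4k^2-(56k-5)\big(3k+\tfrac27\big)=\tfrac34k^2-k+\tfrac{10}7>0 .
\]
So once more it suffices to look at $z=1$, where $S=(L-8)/4$ and $Q_0=\frac{15}{28}(3-L)$. Using $(\frac{15}{28})^2\le\frac7{24}$,
\begin{align*}
144H(1)&\le72(L-8)+(4L+5)(8-L)^2+42(3-L)^2-144\\
&=L^2(4L-17)-(4L+22)<0. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $y=r/(a(\omega)t)$, so that $E=\{y<1\}$. Define
\[
X=\frac1W\Big[(1+bS)\,e_r-aQ\,e_t+\big(bfT\cot\omega-\ell'\big)e_\omega\Big].
\]
This field is locally Lipschitz away from $\{r=0\}\cup\{t=0\}$, a set of codimension three. It equals $\nu$ on $\bC$, and $W^2(|X|^2-1)=b\cN\le0$. On $\del\R^8_+$ we have $\cot\omega=0$ and $e_\omega=-e_1$, so $X\cdot e_1=\cos\theta$.

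In terms of components,
\[
r\dv X=(r\del_r+2)X^r+r(\del_t+4/t)X^t+(\del_\omega+\cot\omega)X^\omega .
\]
Note that $S$ and $Q$ are not differentiated in $\omega$. We have $r\del_ry=y$, $r\del_ty=-ay^2$ and $\del_\omega y=-\ell'y$. So \eqref{eq:ode}, \eqref{eq:flux} and \eqref{eq:slice} give
\[
r\dv X=\frac bW\big[yS_y+2S+4-4yQ+y^2Q_y-\zeta yT_y-\Lambda T\big]=-\frac bW(\Lambda-L)\,T .
\]
By Lemma \ref{lem:scalar}, $\dv X$ is locally integrable, negative in $E$, and positive outside $\overline E$. Its absolute value is at least $c\min(1,|y-1|)/|x|\ge c\dist(x,\bC)/|x|^2$. The divergence theorem now gives
\[
\cA^\theta(P)-\cA^\theta(E)\ge\int_{P\setminus E}\dv X-\int_{E\setminus P}\dv X=\int_{P\Delta E}|\dv X| . \qedhere
\]
\end{proof}

\subsection*{The entire graphs}
Keep $\theta$, $E$, $\bC$ as above, write $\rho=|x|$, and let $\Sigma$ be the link of $\bC$. Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $-(\Delta_\Sigma+|A|^2)$ on invariant functions, under the Jacobi boundary condition. Let $\varphi_1>0$ be the first eigenfunction, with unit $L^2$ norm. We claim that
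\begin{equation}\label{eq:spectrum}
-\tfrac{25}4<\lambda_1<-4,\qquad \lambda_2>0 .
\end{equation}
Applied to smooth deformations, \eqref{eq:strict} bounds the second variation below by $c\int v^2\rho^{-2}$. This gives $\lambda_1>-25/4$. For $j\ge4$ the function $\nu_j=-(a/W)\,x_j/t$ is a Jacobi field. Hence $a/W$ satisfies the boundary condition and $(\Delta_\Sigma+|A|^2)(a/W)=4t^{-2}a/W$. Integrating against $\varphi_1$ gives $\lambda_1<-4$. Finally, the second eigenfunction vanishes at some $\omega_1\in(0,\pi/2)$. On $\{\omega\le\omega_1\}$ the function $\nu_1=(\cos\omega+\ell'\sin\omega)/W$ is positive and is annihilated by $\Delta_\Sigma+|A|^2$. So the Dirichlet eigenvalues of this region are positive, and $\lambda_2$ is one of them.

Define $\gamma\in(1,5/2)$ by $\gamma(5-\gamma)=-\lambda_1$, and fix
\[
\tfrac52<\beta<5-\gamma,\qquad 0<\mu<\min(1,\gamma-1).
\]
The homogeneous invariant Jacobi fields on $\bC$ are the multiples of $\Phi=\rho^{-\gamma}\varphi_1$ and of $\rho^{\gamma-5}\varphi_1$, together with fields of degree greater than $0$ or less than $-5$.

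Extend $\Phi$ to a positive, smooth, invariant, homogeneous function on $\overline{\R^8_+}\setminus\{0\}$. Fix a smooth invariant $1$-homogeneous function $d$ on the same set which is negative in $E$, positive outside $\overline E$, and has $Dd=\nu$ on $\bC$. Near $\bC$ fix an invariant $0$-homogeneous vector field $Y$, tangent to $\del\R^8_+$, with $Y\cdot Dd=1$. Graphs over $\bC$ or $\bC\times\R$ are taken along the flow of $Y$, so that their height is $d$. By (F1), the interface of a minimizer close to $E$ or $E\times\R$ is such a graph away from $\{\rho=0\}$. By elliptic estimates, if the heights are $O(\eps_j)$ with $\eps_j\to0$, then after division by $\eps_j$ they subconverge smoothly to a Jacobi field.

Write $(x,s)$ for points of $\R^8\times\R$, and $Z_R=\{\rho<R,\ |s|<R\}$. Call $F\subset\R^9_+$ \emph{admissible} if it is invariant and its slices $F_s\subset\R^8_+$ are non-increasing in $s$. For an entire admissible minimizer, the limits $F_{\pm\infty}$ of the slices are minimizers, by (F1) applied to vertical translates.

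\begin{lemma}\label{lem:jacobi}
Let $v$ be an invariant Jacobi field on $(\bC\times\R)\cap Z_1$ with $|v|\le\rho^{-\beta}$. Then there is a function $\xi_v(s)$ such that, in $Z_{1/2}$,
\[
|v-\xi_v(s)\Phi|\le C_0\rho^{1+\mu-\gamma},\qquad \|\xi_v\|_{C^2}\le C_0 ,
\]
with $C_0$ independent of $v$. If $\del_sv<0$, then $\xi_v'<0$.
\end{lemma}

\begin{proof}
The quotient $v/\Phi$ has zero Neumann data and is annihilated by the operator $\Phi^{-2}\dv(\Phi^2\nabla\,\cdot\,)$. On functions of $(\rho,s)$ this operator is
\[
\mathcal L=\del_\rho^2+(6-2\gamma)\rho^{-1}\del_\rho+\del_s^2 .
\]
Let $q=\beta-\gamma$, so that $0<q<5-2\gamma<3$. For $0<s_1<1$ let $\psi=(|s|-s_1)_+$. Then
\[
\mathcal L(\rho^{-q}\psi^5)=-q(5-2\gamma-q)\rho^{-q-2}\psi^5+20\rho^{-q}\psi^3\le C_1\quad\text{in }Z_1,
\]
since this expression is positive only where $\psi\le C\rho$. Also $\mathcal L\rho^{2\gamma-5}=0$. The maximum principle gives
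\[
|v/\Phi|\le C\big(\rho^{-q}\psi^5+C_1(2-s^2)\big)+\eps\rho^{2\gamma-5}
\]
for every $\eps>0$. Hence $|v|\le C\Phi$ on each smaller cylinder.

By scaled elliptic estimates $|\del_sv|\le C\Phi/\rho$. So the difference $v(x,s+\sigma)-v(x,s)$ is a Jacobi field bounded by $C|\sigma|^{q'}\rho^{-\beta}$, where $q'=\min(q,1/2)$. By the previous paragraph it is bounded by $C|\sigma|^{q'}\Phi$ on a smaller cylinder. Repeating this, the $k$-th differences are $O(|\sigma|^{kq'}\Phi)$ for every $k$. The characterization of H\"older spaces by differences yields $|\del_s^kv|\le C_k\Phi$ in $Z_{3/4}$ for every $k$.

For fixed $s$ we now have $(\Delta_\bC+|A|^2)v=-\del_s^2v=O(\rho^{-\gamma})$. No homogeneous invariant Jacobi field has degree in $(-\gamma,1+\mu-\gamma]$, and $\mu<1$. Separation of variables therefore gives the expansion. The same applies to $\del_s^kv$, which bounds the derivatives of $\xi_v$.

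If $\del_sv<0$, then $V=-\rho^\gamma\int_\Sigma\del_sv\,\varphi_1$ is a positive solution of $\mathcal LV=0$. It is continuous up to $\rho=0$, where it equals $-\xi_v'$. Since $|\nabla V|\le C/\rho$ and $6-2\gamma>1$, the field $\rho^{6-2\gamma}\nabla V$ has no flux through $\{\rho=0\}$. So $V(0,s)$ equals the weighted mean of $V$ over small half-circles about $(0,s)$, and is positive.
\end{proof}

Part (3) of the next lemma is a capillary version of an estimate of Hardt and Simon \cite{HS}.

\begin{lemma}\label{lem:liouville}
Let $P\subset\R^8_+$ be an entire minimizer.
\begin{enumerate}
\item If $P\subset E$ near $\del B_R$, then $P\subset E$ in $B_R$.
\item If $|d|\le K\rho^{-\beta}$ on $P\Delta E$ for some $K$, then $P=E$.
\item If $P$ is invariant and $\emptyset\ne P\subset E$, then outside a ball its interface is a graph over $\bC$ of height $O(\rho^{1/4-\gamma})$.
\end{enumerate}
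Parts (1) and (3) also hold with $P$ and $E$ replaced by their complements.
\end{lemma}

\begin{proof}
(1) In $B_R$ the set $P\cap E$ competes with $P$. Submodularity gives $\cA^\theta(P\cup E)\le\cA^\theta(E)$ there, and \eqref{eq:strict} applies.

(2) Far out, the interface is the graph of a function $v$ with $|v|+\rho|\nabla v|\le C\rho^{-\beta}$. Let $\psi$ be a standard cutoff between $B_R$ and $B_{2R}$. Let $P'$ pass from $P$ to $E$ through the graph of $\psi v$, and let $P''$ pass from $E$ to $P$ through the graph of $(1-\psi)v$. The terms linear in $v$ cancel, so
\[
\cA^\theta(P')+\cA^\theta(P'')-\cA^\theta(P)-\cA^\theta(E)\le CR^{5-2\beta}.
\]
Since $\cA^\theta(P'')\ge\cA^\theta(P)$, we get $\cA^\theta(P')-\cA^\theta(E)\le CR^{5-2\beta}$. Let $R\to\infty$ and use \eqref{eq:strict}.

(3) Let $E'\subset E$ be a tangent cone of $P$ at infinity, with interface $M'\ne\emptyset$. Suppose the closed links of $M'$ and $\bC$ are disjoint. Then for every $e\perp e_1$ we have $E'+e\subset E$ outside a ball, and hence everywhere by (1). So $E$ contains a hyperplane $\{x_1=\text{const}>0\}$. But both $E$ and its complement meet every such hyperplane. The links therefore touch.

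The orbit of a point of $\overline\bC\setminus\{0\}$ has dimension at least $4$, whereas $\dim\sing M'\le3$. So every touching point is regular. By the strong maximum principle, the Hopf lemma and the connectedness of $\reg M'$, we get $E'=E$.

Thus far out the interface of $P$ is the graph of a function $-p\le0$, and $p/\rho\to0$ together with its scaled derivatives. The function $p$ solves a linear oblique problem whose rescalings converge to the Jacobi problem. By the Harnack inequality, either $p\equiv0$, or $p$ is comparable on $\{\rho=R\}$ to $\bar p(R)=\int_\Sigma p(R\,\cdot)\varphi_1>0$. In the second case $p(R\,\cdot)/\bar p(R)$ subconverges to a positive Jacobi field on $\bC$. The $\varphi_1$-component of such a field is $c_1\rho^{-\gamma}+c_2\rho^{\gamma-5}$ with $c_1,c_2\ge0$. Hence $\limsup_{R\to\infty}\bar p(2R)/\bar p(R)\le2^{-\gamma}$, and the bound follows.

The proofs for the complements are the same.
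\end{proof}

\begin{lemma}\label{lem:axis}
For each $\vartheta>0$ there is $\sigma>0$ with the following property. Let $F$ be an admissible minimizer in $Z_1$, and suppose that $|d|\le\eps\rho^{-\beta}$ on $(F\Delta(E\times\R))\cap Z_1$ for some $\eps>0$. Then $|d|\le\vartheta\eps\rho^{-\beta}$ at the points of this set with $\rho<\sigma$ and $|s|\le1/2$.
\end{lemma}

\begin{proof}
Otherwise there are $F_j$, $\eps_j$ and violating points $(x_j,s_j)$ with $x_j\to0$. Translate by $-s_je_9$ and dilate by $1/|x_j|$. The hypothesis then holds on regions exhausting the space, with constant $\eps_j'=\eps_j|x_j|^{-1-\beta}$. At the violating point $\rho=1$ and $|d|>\vartheta\eps_j'$. In particular $\eps_j'$ is bounded, and we may assume it converges.

If the limit is positive, we obtain an entire admissible minimizer $F\neq E\times\R$. But Lemma \ref{lem:liouville}(2) gives $F_{\pm\infty}=E$, which contradicts the monotonicity of the slices.

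If the limit is zero, we obtain a non-zero invariant Jacobi field $v$ on $\bC\times\R$ which is monotone in $s$ and has $|v|\le\rho^{-\beta}$. Its limits as $s\to\pm\infty$ are Jacobi fields on $\bC$ with the same bound. They vanish, because $-\beta$ is not the degree of a homogeneous one. So $v=0$, a contradiction.
\end{proof}

Fix $\delta_0>0$ so small that $C_0\delta_0\le1/8$, and $\delta_0\rho^{-\beta}\le\Phi/2$ for $1/2\le\rho\le1$. Call an admissible minimizer $F$ in $Z_1$ \emph{$\eps$-tilted} if
\begin{equation}\label{eq:tilted}
\{d<-\eps s\Phi-\eps\delta_0\rho^{-\beta}\}\subset F\subset\{d\le-\eps s\Phi+\eps\delta_0\rho^{-\beta}\}\quad\text{in }Z_1 .
\end{equation}

\begin{lemma}\label{lem:zoom}
Let $F_j$ be admissible minimizers in $Z_1$ with $|d|\le K\eps_j\rho^{-\beta}$ on $(F_j\Delta(E\times\R))\cap Z_1$, where $\eps_j\to0$. Suppose their heights divided by $\eps_j$ converge to $v$, and that $\xi_v(s_0)=0$ and $\xi_v'(s_0)=-m<0$ for some $|s_0|\le1/4$. Let $\tau\le1/4$ be small, depending only on an upper bound for $K/m$. Then $(F_j-s_0e_9)/\tau$ is $(m\tau^{-\gamma}\eps_j)$-tilted for large $j$.
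\end{lemma}

\begin{proof}
By Lemma \ref{lem:jacobi}, in $Z_1$ we have
\[
\big|\tau^{-1}v(\tau x,s_0+\tau s)+m\tau^{-\gamma}s\Phi\big|\le CK\tau^{\mu-\gamma}\rho^{-\gamma}\le\tfrac12\delta_0m\tau^{-\gamma}\rho^{-\beta}
\]
when $\tau$ is small. This gives \eqref{eq:tilted} on $\{\rho\ge\sigma\}$, for any fixed $\sigma>0$ and large $j$. If $\sigma$ is small, then on $\{\rho<\sigma\}$ we have $\Phi\le\frac12\delta_0\rho^{-\beta}$. In the same region Lemma \ref{lem:axis} gives $|d|\le\frac12\delta_0m\tau^{-\gamma}\eps_j\rho^{-\beta}$ on the rescaled symmetric difference. So \eqref{eq:tilted} holds there too.
\end{proof}

\begin{lemma}\label{lem:start}
There are $\eps$-tilted minimizers with $\eps>0$ arbitrarily small.\end{lemma}

\begin{proof}
Fix a non-zero smooth function $\chi(\rho)\ge0$ supported in $[2,3]$, and let $\eps$ be small. Let $P_\pm$ minimize $\cA^\theta(P)\mp\eps\int_P\chi$ among sets equal to $E$ outside $B_{1/\eps}$. By submodularity, such a problem has a largest minimizer. We always choose that one, which is invariant. Submodularity and \eqref{eq:strict} also give $P_-\subset E\subset P_+$.

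Let $I=\int_{P_\pm\Delta E}|d|\rho^{-2}$. By \eqref{eq:strict},
\[
I\le C\eps\,|(P_\pm\Delta E)\cap\spt\chi|\le C\eps\sqrt I ,
\]
where the second step uses $|\{|d|\le\sigma\}\cap\spt\chi|\le C\sigma$ with $\sigma=\sqrt I$. Thus $I\le C\eps^2$. By (F1) and elliptic estimates, the heights of $P_\pm$ are $O(\eps)$ on compact subsets of $\overline\bC\setminus\{0\}$. Divided by $\eps$, they subconverge to functions $p_\pm$ with $\int_\bC p_\pm^2\rho^{-2}<\infty$. Apply Lemma \ref{lem:axis} to $P_\pm\times\R$ with $\vartheta=1/2$. It shows that the supremum of $\rho^\beta|d|$ over $(P_\pm\Delta E)\cap B_1$ is unchanged on removing $B_\sigma$. So this supremum is $O(\eps)$.

Next minimize $\cA^\theta(F)+\eps\int_F\chi\tanh s$ among sets which agree outside $Z_{1/\eps}$ with
\[
\big(P_+\times(-\infty,0)\big)\cup\big(P_-\times(0,\infty)\big).
\]
We have $|\tanh s|\le1$, and $P_\pm\times\R$ are minimizers for their problems by slicing. So by submodularity the energy does not increase when $F$ is replaced by $(F\cup(P_-\times\R))\cap(P_+\times\R)$. Nor does it increase under non-increasing rearrangement along vertical lines: this does not increase the area of the interface or the volume term, and it preserves the wetted area. We obtain an admissible minimizer $F^\eps$ of this problem, trapped between $P_-\times\R$ and $P_+\times\R$. It minimizes $\cA^\theta$ in $Z_{1/\eps}\cap\{\rho<2\}$.

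Along a sequence $\eps\to0$, the heights of $F^\eps$ divided by $\eps$ converge to a function $v$ on $\bC\times\R$. It satisfies the Jacobi boundary condition, the bound $|v|\le K\rho^{-\beta}$ for $\rho<1$, and
\[
(\Delta+|A|^2)v=\chi\tanh s,\qquad p_-\le v\le p_+,\qquad \del_sv\le0 .
\]
The function $-\del_sv$ is a non-negative, non-zero supersolution, hence positive. By Lemma \ref{lem:jacobi}, $\xi_v'<0$ on $\R$. The sum of the limits of $v$ as $s\to\pm\infty$ is a Jacobi field in $L^2(\bC,\rho^{-2})$, so it vanishes by separation of variables. Hence $\xi_v(+\infty)=-\xi_v(-\infty)$, and $\xi_v$ has a zero. Translate this zero to $s=0$ and apply Lemma \ref{lem:zoom}.
\end{proof}

The last ingredient holds in every dimension. Following \cite{ELZ, WWXZ}, set $\phi=1-\cos\theta\,\nu_1$ and $g=\nu_{n+1}/\phi$. Since $(\Delta+|A|^2)\phi=|A|^2$, and $\phi$ satisfies the Jacobi boundary condition,
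\begin{equation}\label{eq:g}
\dv(\phi^2\nabla g)=-\phi|A|^2g,\qquad \del_\eta g=0 .
\end{equation}
Also, integrating $\dv(\psi\nabla x_1)$ gives, for $\psi\ge0$ with compact support in $\reg M$,
\begin{equation}\label{eq:trace}
\sin\theta\int_{\del M}\psi\le\int_M|\nabla\psi| .
\end{equation}

\begin{lemma}\label{lem:harnack}
There are $K,C>1$, depending only on $n$ and $\theta$, with the following property. Let $M$ be the interface of an entire minimizer, with $0\in\overline M$. Let $v\ge0$ be bounded and smooth on $\reg M\cap B_{KR}$, with $\dv(\phi^2\nabla v)\le0$ and $\del_\eta v=0$. Then
\[
\int_{M\cap B_R}v\le CR^n\inf_{\reg M\cap B_R}v .
\]
If $v>0$, then also $\int_{M\cap B_R}|\nabla\log v|^2\le CR^{n-2}$.
\end{lemma}

\begin{proof}
This is the weak Harnack inequality of \cite{BG}, and we check the ingredients of its proof. We may add a small positive constant to $v$. The weight $\phi^2$ is bounded above and below. The area of $M\cap B_R$ is comparable to $R^n$, by (F1) and (F2). The singular set has zero capacity by (F2), so cutoff functions need not vanish near it. The Michael--Simon inequality holds without a boundary term, by \eqref{eq:trace}.

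Testing with $\psi^2v^q$, $q<0$, produces no boundary terms. Moser iteration then gives the usual reverse H\"older inequalities for $v$ up to exponent $1$, and for $1/v$ up to exponent $\infty$. The choice $q=-1$ gives the estimate for $\nabla\log v$, and (F4) turns this into a bound for the mean oscillation of $\log v$. The abstract John--Nirenberg lemma of \cite{BG} joins these estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By adding variables and replacing $u$ with $-u$, we may assume that $n=8$ and $\theta\le\pi/2$.

\emph{Step 1: iteration.} Suppose $F_j$ are $\eps_j$-tilted with $\eps_j\to0$. Any limit $v$ of the normalized heights satisfies $|v+s\Phi|\le\delta_0\rho^{-\beta}$. By Lemma \ref{lem:jacobi}, $\|\xi_v+s\|_{C^2}\le1/8$. So Lemma \ref{lem:zoom} applies with a fixed $K$ and with $m\in[7/8,9/8]$. Arguing by contradiction, we find $\tau\le1/4$ and $\eps_*>0$ with the following property. If $F$ is $\eps$-tilted and $\eps\le\eps_*$, then $(F-s_0e_9)/\tau$ is $\eps'$-tilted for some $|s_0|\le1/4$ and some $\eps'\in[\frac12\tau^{-\gamma}\eps,\,2\tau^{-\gamma}\eps]$.

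Apply this repeatedly to the sets of Lemma \ref{lem:start}, stopping when the tilt first exceeds $\eps_*$. The number of steps tends to infinity as the initial tilt tends to zero. The final sets therefore subconverge to an entire admissible minimizer $F$. Put $R_k=\tau^{-k}$. By a diagonal argument, for each $k\ge0$ the set $(F-s_ke_9)/R_k$ is $\eps_k$-tilted, where
\[
|s_k|\le R_k/3,\qquad \eps_*R_k^{-\gamma-1/2}\le\eps_k\le CR_k^{-\gamma+1/2} .
\]
In particular $E\times\R$ is a tangent cone of $F$ at infinity.

\emph{Step 2: $F$ is the subgraph of a locally bounded function.} Let $s\to1$ in \eqref{eq:tilted}. By the choice of $\delta_0$,
\begin{equation}\label{eq:gap}
F_{+\infty}\subset\{d\le-cR_k^{1/2-\gamma}\}\quad\text{in }\{R_k/2<\rho<R_k\},\ \text{ for every }k .
\end{equation}
By Lemma \ref{lem:liouville}(1), $F_{+\infty}\subset E$. If this set were non-empty, \eqref{eq:gap} would contradict Lemma \ref{lem:liouville}(3). So $F_{+\infty}=\emptyset$, and in the same way $F_{-\infty}=\R^8_+$. By the Hausdorff convergence in (F1), the interface of $F$ has bounded height over bounded sets. Thus $F=\{s<u(x)\}$ with $u$ locally bounded on $\overline{\R^8_+}$.

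\emph{Step 3: regularity.} The function $g$ in \eqref{eq:g} is non-negative, and is not identically zero because $F$ is not a vertical cylinder. Apply Lemma \ref{lem:harnack} in large balls centered at a boundary point of $\reg M$. It gives a positive lower bound for $\nu_9$ on each bounded part of $\reg M$. Hence $u$ is locally Lipschitz, and so smooth in the interior. Tangent cones at boundary points inherit the lower bound, so they are planar by (F3), and those points are regular by (F1). Therefore $u$ is smooth up to the boundary and solves \eqref{eq:pde}. It is not affine, since $F$ has a singular tangent cone at infinity.
\end{proof}

\subsection*{Boundary growth}
We now return to arbitrary $n$ and $\theta$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $u$ be a non-affine solution with $u(0)=0$. Its graph $M$ is smooth up to the boundary. Let $g>0$ be as in \eqref{eq:g}, let $K$ be as in Lemma \ref{lem:harnack}, and put $m(R)=\inf_{M\cap B_R}g$. We claim that for some $\eps=\eps(n,\theta)>0$,
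\begin{equation}\label{eq:decay}
m(KR)\le(1-\eps)\,m(R)\quad\text{for all sufficiently large }R .
\end{equation}
If not, then for each $j$ some non-affine solution violates this with $\eps=1/j$ at arbitrarily large radii. Rescale each by such a radius, chosen so large that the result is within $1/j$ of a tangent cone at infinity. A subsequence of the rescaled graphs $M_j$ converges to a minimizing cone $M'$. By (F3), $M'$ is a limit of cones which are singular at the origin. By (F1), it is not planar.

Let $\tilde g_j=g_j/\inf_{M_j\cap B_K}g_j$. Lemma \ref{lem:harnack}, applied to $\tilde g_j-1$, shows that $\int_{M_j\cap B_1}|\tilde g_j-1|\to0$. Let $\psi\ge0$ be smooth and supported in $B_1$, near an interior regular point of $M'$. By \eqref{eq:g} and smooth convergence,
\[
\int_{M_j}\phi|A|^2\psi\le\int_{M_j}\phi|A|^2\tilde g_j\psi=-\int_{M_j}(\tilde g_j-1)\dv(\phi^2\nabla\psi)\longrightarrow0 .
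\]
So $A\equiv0$ on $\reg M'$, which contradicts (F3). This proves \eqref{eq:decay}.

Iterating \eqref{eq:decay} gives $m(R)=O(R^{-2q})$ for some $q=q(n,\theta)>0$. By Lemma \ref{lem:harnack},
\[
\int_{M\cap B_R}g=O(R^{n-2q}),\qquad \int_{M\cap B_R}|\nabla\log g|^2=O(R^{n-2}).
\]
Apply \eqref{eq:trace} to $\sqrt g$ times a cutoff, and use the Cauchy--Schwarz inequality. This yields $\int_{\del M\cap B_R}\sqrt g=O(R^{n-1-q})$. The vertical projection of $\del M$ onto $\del\R^n_+$ has Jacobian $\nu_{n+1}/\sin\theta\le C\sqrt g$. Hence
\[
\haus^{n-1}\big(\{x\in\del\R^n_+:|x|<R,\ |u(x)|<R\}\big)=O(R^{n-1-q}).
\]
Put $\alpha=q/(2n)$, and use this with $R^{1+2\alpha}$ in place of $R$. Since $(1+2\alpha)(n-1-q)<n-1$, we find that
\begin{equation}\label{eq:large}
|u|\ge R^{1+2\alpha}\quad\text{on }\del\R^n_+\cap B_R,\ \text{ outside a set of measure }o(R^{n-1}).
\end{equation}

Suppose that $u\le C(1+|x|)^{1+\alpha}$ on $\del\R^n_+$. Then for large $R$ the values in \eqref{eq:large} are negative. By (F1), any tangent cone at infinity has a wetted region of measure zero. If instead $-u$ obeys the bound, the wetted region has full measure. Neither is possible, because by (F2) the interface of the cone has a regular boundary point.
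\end{proof}

\section{Further Remarks}\label{sec:further}

\subsection{The remaining dimensions}
By \cite{WZ} and Theorem \ref{thm:cone}, $k_*(\theta)\in\{5,6,7\}$ for every angle. The Bernstein property for \eqref{eq:pde} holds at every angle when $n\le5$, by \cite{ELZ, WZ}, and fails at every angle when $n\ge8$. Only $n=6,7$ remain, for angles away from $\pi/2$, and this paper does not decide them. Near $0$ and $\pi$ the question is tied by \cite{CEL} to the one-phase problem, whose critical dimension is shown to be seven in the recent preprint \cite{OAI}.

\subsection{Boundary singular sets}
For $n\ge7$, the product $E\times\R^{n-7}$ is a minimizer whose singular set is an $(n-7)$-plane in $\del\R^{n+1}_+$. So the bound $n-7$ for the dimension of the boundary singular set, conjectured in \cite{FTW}, could not be improved at any angle.

\subsection{Conditions on the gradient}
On $\del\R^n_+$ a solution satisfies $|D_1u|=|\cot\theta|\sqrt{1+|D'u|^2}$, where $D'$ is the tangential gradient. So for $\theta\ne\pi/2$, Theorem \ref{thm:main}(1) shows that $u$ is affine as soon as the single derivative $D_1u$ is $O(|x|^\alpha)$ along the boundary. Our exponent $\alpha$ comes from a compactness argument, and we do not know its optimal value.

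\end{document}
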